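# Collapsed limits of Einstein manifolds need not be manifolds almost everywhere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct closed simply connected Einstein 7-manifolds with $\mathrm{Ric}=6g$ that collapse to a three-dimensional space which fails to be locally contractible on a set of positive measure. This set can be prescribed. So the Einstein equation does not force a collapsed limit to be a topological manifold on an open set of full measure. The main tool is a surgery theorem for closed Einstein manifolds with torus symmetry, which can be iterated indefinitely.

## 1. Introduction

Let $M_i^n\to(X,d,\nu)$ be a collapsing sequence with a uniform lower Ricci bound. Yamaguchi's fibration theorem [Ya] fails in this setting [An1]. Kapovitch–Wilking [KW] and Jansen [Ja] proved a substitute: outside a set of small measure, and at a typical scale, $M_i$ looks like the product of a Euclidean space and a compact space.

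These results concern sets of large measure, not open sets. To upgrade them to a fibration over a manifold, one first needs a positive answer to the following question, posed by Naber [Na, §3].

> Does $X$ contain an open subset of full measure that is a topological manifold?

The best known results are these.

* Almost every point of $X$ is *regular*, meaning that its tangent cone is Euclidean [CC], and the dimension of this cone is almost everywhere constant [CN]. The answer is yes without collapse [CC], and for limits of dimension one [Ho] or two [BD].
* Under a lower Ricci bound alone, the answer is no. Hupp–Naber–Wang [HNW] and Zhou [Z1, Z2] constructed limits that are nowhere manifolds. They use warped products with tiny round spheres, so the Ricci curvature is unbounded above.
* Limits of Einstein 4-manifolds with bounded Euler characteristic are orbifolds away from finitely many points [CT, NT]. In higher dimensions there is an $\varepsilon$-regularity theorem under a maximal rank condition on the local fundamental group [NZ]. Ozuch's recent Einstein 4-manifolds [Oz] collapse to a disc whose boundary has Hausdorff dimension $4/3$.

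To my knowledge the question has remained open for Einstein manifolds, and even under a two-sided Ricci bound. We answer it negatively for closed Einstein manifolds.

Let $\Delta=\{t\in\mathbb R^4:t_j\ge0,\ \sum t_j=1\}$. This is the quotient of the unit sphere $S^7\subset\mathbb C^4$ by $T^4$. Let $d_0$ be the quotient distance and $\nu_0$ the normalized Lebesgue measure, and put $\Omega=\{t\in\Delta:\text{all }t_j>1/5\}$.

**Theorem A.** *Let $K\subset\Omega$ be any nonempty compact set with empty interior. There are closed simply connected 7-manifolds $(M_i,g_i)$ with $\mathrm{Ric}=6g_i$ which converge, with normalized volumes, to a space $(X,d,\nu)$ with the following properties. Here $C$ is a universal constant.*

1. *$X=\Delta\setminus\bigcup_jB_j$ and $C^{-1}d_0\le d\le Cd_0$. The $B_j$ are open ellipsoids with disjoint closures in $\Omega\setminus K$. Their diameters tend to zero, and they accumulate exactly on $K$.*
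2. *$\nu\le C\nu_0$ on $X$, and $\nu\ge C^{-1}\nu_0$ on $K$.*
3. *For every neighbourhood $O\subset X$ of a point of $K$, the image of $H_2(O)\to H_2(X)$ has infinite rank.*

We may take $K$ to be a Cantor set filling as much of $\Omega$ as we like. Almost every point of $K$ is then regular, but none has a manifold neighbourhood. The points of $\partial B_j$ are not regular, since their tangent cones are bi-Lipschitz to a half-space. Thus the regular set is not open, and the closure of the singular set has positive measure. By [Ho, BD], three is the least dimension of a limit that can answer the question negatively.

**Corollary.** *For every $n\ge7$ there is a compact limit of closed Einstein $n$-manifolds, with fixed positive Einstein constant, that is not locally contractible at any point of a set of positive limit measure.*

In these examples the manifold points are still dense, and $b_2(M_i)\to\infty$. I do not know whether an Einstein limit can be nowhere a manifold.

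**Method and credit.** We divide an Einstein manifold by a large cyclic subgroup of a torus of isometries. This makes one circle short. We then fill that circle with a Riemannian Schwarzschild metric, placed at a critical point of an explicit function $W$. The result is again smooth, Einstein and nondegenerate (Theorem B), so the step can be repeated. The direction of the circle in a 4-torus has three parameters, which suffices to move the critical point through an open set.

Anderson used Schwarzschild surgery to produce almost Ricci-flat metrics [An1]. Circle fillings give Einstein metrics with negative constant in [An2, Ba]. Small black holes are glued into Lorentzian spacetimes in [Hi], and into static solutions with positive cosmological constant in [LR, St]. In those static constructions each horizon is allowed its own surface gravity, which in Riemannian signature means cone singularities. The function $W$ is the black brane effective action of [EHNO]. Solving modulo obstructions follows [Bi], and Lemma 1 linearizes the uniqueness argument of Israel and Robinson [Is, Ro]. The proofs below use only standard Riemannian geometry and elliptic theory.

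## 2. The surgery theorem

Fix $\lambda$ and put $\mathcal R(g)=\mathrm{Ric}_g-\lambda g$. For 1-forms $\xi$ and symmetric 2-tensors $u$, set
$$\delta^*\xi=\tfrac12\mathcal L_{\xi^\sharp}g,\qquad \bar u=u-\tfrac12(\operatorname{tr}u)g,\qquad \beta u=-\operatorname{div}\bar u,$$
$$P=\beta\delta^*=\tfrac12(\nabla^*\nabla-\mathrm{Ric}),\qquad L=\tfrac12\Delta_L-\lambda,$$
where $\Delta_L$ is the Lichnerowicz Laplacian. For every metric, $\beta\mathcal R(g)=0$, and the linearization of $\mathcal R$ is $L-\delta^*\beta$ [Be, 1.174]. If $\mathcal R(g)=0$, then $L=\frac12\nabla^*\nabla-\mathring R$. In that case diffeomorphism invariance and the Bianchi identity give
$$L\delta^*=\delta^*P,\qquad \beta L=P\beta. \tag{1}$$

Let $T=\mathfrak t/\Lambda$ be a $k$-torus, and let $\hat T=T\rtimes\{1,\iota\}$, where $\iota$ acts by inversion. Suppose that $\hat T$ acts on a closed manifold $M$ of dimension $n=k+3$. *Invariant* means $\hat T$-invariant. An invariant Einstein metric is **nondegenerate** if $L$ and $P$ are injective on invariant sections.

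A **standard chart** is an open set $U\times T\subset M$, with $U\subset\mathbb R^3$, on which $T$ acts by translation and $\iota(x,\theta)=(x,-\theta)$. In such a chart an invariant metric has the form $h+G$. Here $h$ is a metric on $U$ and $G(x)$ is an inner product on $\mathfrak t$.

Fix a basis of $\mathfrak t$. Throughout, $d\mu$ denotes Riemannian volume divided by the covolume of the lattice. On invariant functions it equals $\sqrt{\det h\det G}\,dx$. For $0\ne w\in\mathfrak t$, define
$$W(x)=|w|_{G(x)}\sqrt{\det G(x)}.$$

Suppose that $w\in\Lambda$ is primitive and that its Killing field has no zeros. The circle $\mathbb Rw/\mathbb Zw$ then has finitely many stabilizers, all finite. So its subgroup $\mathbb Z_p$ acts freely for every large prime $p$. The quotient $M/\mathbb Z_p$ carries an action of $\hat T_p$, where
$$T_p=\mathfrak t/(\Lambda+\mathbb Z\,w/p).$$
Given an open ellipsoid $B\Subset U$, remove $B\times T_p$ from $M/\mathbb Z_p$ and collapse each $w$-circle in $\partial B\times T_p$ to a point. The result is a closed $\hat T_p$-manifold $M_p(B)$. We have replaced $D^3\times T^k$ by $S^2\times D^2\times T^{k-1}$.

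**Theorem B.** *Let $g$ be a nondegenerate invariant metric on $M$ with $\mathrm{Ric}=\lambda g$. Let $w$ be as above, and let $x_0\in U$ be a nondegenerate critical point of $W$. For every large prime $p$ there are an ellipsoid $B_p$ and a nondegenerate invariant metric $g_p$ on $M_p(B_p)$ with $\mathrm{Ric}=\lambda g_p$. As $p\to\infty$:*

*(a) $B_p$ shrinks to $x_0$, and the ratios of its axes, measured by $h(x_0)$, tend to $1$;*

*(b) the lift of $g_p$ converges to $g$ in $C^2$ on compact subsets of $M\setminus(\{x_0\}\times T)$;*

*(c) uniformly over $U\setminus\overline{B_p}$, we have $(1-o(1))h\le h_p\le(16+o(1))h$ and $G_p\le(1+o(1))G$.*

Sections 3–5 prove this theorem.

## 3. The model

In this section $\lambda=0$. Let $N$ be obtained from $\{z\in\mathbb R^3:|z|\ge1\}\times(\mathfrak t/\mathbb Zw)$ by collapsing the $w$-circles over the *horizon* $|z|=1$. For an inner product $G$ on $\mathfrak t$, put
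$$m=\frac{|w|_G}{8\pi},\qquad d\tau=\frac{G(w,\cdot)}{|w|_G},\qquad V=\frac{|z|-1}{|z|+1},$$
$$b=\frac{m^2}4\Big(1+\frac1{|z|}\Big)^4|dz|^2+G-(1-V^2)\,d\tau^2. \tag{2}$$
The period of $\tau$ is $8\pi m$. Hence $b$ is smooth and Ricci-flat: it is the product of the Schwarzschild metric on $S^2\times\mathbb R^2$ with the flat space $w^\perp$.

Polar coordinates on $\mathbb R^2$ are $(\log|z|,\tau/4m)$. Changing $G$ changes the angle by a linear function on $\mathfrak t/\mathbb Rw$. So the smooth structure of $N$ is independent of $G$, and $b$ depends smoothly on $G$. We integrate invariant functions on $N$ using $d\mu=\sqrt{\det b}\,dz$. The notation $u=\mathcal O(|z|^a)$ means that $|\nabla^ju|\le C_j|z|^{a-j}$ for all $j$.

The functions
$$f_i=\tfrac14m^2(1+|z|^{-2})z_i,\qquad i=1,2,3,$$
are smooth on $N$. They satisfy $\sum_j\partial_j\big((1-|z|^{-2})\partial_jf_i\big)=0$, which says that they are harmonic. Therefore the tensors $H_i=\nabla^2f_i$ are trace-free and divergence-free, and $P\,df_i=0$ and $LH_i=0$. Also,
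$$\nabla f_i=\partial_{z_i}+\mathcal O(|z|^{-1}),\qquad H_i=\mathcal O(|z|^{-2})\qquad\text{at infinity}. \tag{3}$$
Each nontrivial combination of the $f_i$ has a critical point on the horizon, so its gradient cannot be parallel near the horizon. Hence the $H_i$ are linearly independent on $\{|z|<2\}$.

We shall repeatedly use the following fact.

**(M)** A $\mathfrak t$-invariant 1-form $\xi$ on $N$ with $\nabla^*\nabla\xi=0$ that tends to zero as $|z|\to\infty$ vanishes.

This is the maximum principle for the subharmonic function $|\xi|^2$.

**Lemma 1.** *If $u$ is invariant, $L_bu=0$ and $|u|\le C|z|^{-1/2}$, then $u\in\operatorname{span}(H_1,H_2,H_3)$.*

*Proof.* Elliptic estimates give $u=\mathcal O(|z|^{-1/2})$. By (M), $u(v,\cdot)=0$ for each parallel field $v\in w^\perp$. So we may work on the four-dimensional factor. By (1) and (M), $\beta u=0$. Thus $u$ solves the linearized Ricci-flat equation.

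*Step 1: a gauge.* Write $b=d\ell^2+V^2d\tau^2+R^2\gamma$, where $\ell$ is the distance to the horizon and $\gamma$ is the unit round metric. Then
$$V^2=1-\frac{2m}R,\qquad V':=\partial_\ell V=\frac{(1-V^2)^2}{4m}.$$
Define $\Xi=\zeta\partial_\ell+Y$, with $Y$ tangent to the spheres, by
$$2\partial_\ell\zeta=u(\partial_\ell,\partial_\ell),\qquad R^2\gamma(\partial_\ell Y,\cdot)=u(\partial_\ell,\cdot)|_{TS^2}-d_{S^2}\zeta .$$
We integrate the first equation from $\ell=0$ and the second from $\ell=\infty$. The latter is possible because $|\partial_\ell Y|_\gamma=O(R^{-3/2})$. Since $\zeta$ is odd and $Y$ is even in $\ell$, the field $\Xi$ is smooth. It is $\mathcal O(|z|^{1/2})$.

By construction and $\iota$-invariance,
$$u':=u-\mathcal L_\Xi b=2V\dot V\,d\tau^2+R^2\kappa=\mathcal O(|z|^{-1/2})$$
for a function $\dot V$ and a family $\kappa(\ell)$ of tensors on $S^2$. On the normal plane to the horizon, $u'$ is rotation invariant and vanishes on $\partial_\ell$, so it is zero there. Parity then gives $\dot V=O(\ell^3)$.

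*Step 2: $\dot V=0$.* A metric $V^2d\tau^2+h$ is Ricci-flat exactly when $\Delta_hV=0$ and $V\mathrm{Ric}_h=\nabla^2V$. Let $q=|\nabla V|$ and $\mathbf n=\nabla V/q$. Let $\mathrm{II}$ be the second fundamental form of the level sets of $V$, and $\mathrm{II}^\circ$ its trace-free part. For a solution,
$$|\nabla^2V|^2=\tfrac32(\partial_{\mathbf n}q)^2+2|\nabla^\top q|^2+q^2|\mathrm{II}^\circ|^2 .$$
Bochner's formula therefore reads
$$\Delta\log q=-\tfrac12(\partial_{\mathbf n}\log q)^2+V^{-1}\partial_{\mathbf n}q+|\mathrm{II}^\circ|^2.$$
In terms of $\varphi=\log\big(4mq/(1-V^2)^2\big)$, this is
$$\frac V{(1-V^2)^2}\operatorname{div}\Big(\frac{(1-V^2)^2}V\nabla\varphi\Big)=|\mathrm{II}^\circ|^2-\tfrac12(\partial_{\mathbf n}\varphi)^2. \tag{4}$$

For $b+su'$, equation (4) holds locally up to $O(s^2)$. Both $\varphi$ and $\mathrm{II}^\circ$ vanish at $s=0$. So the first variation
$$\dot\varphi=\frac{\partial_\ell\dot V}{V'}+\frac{4V\dot V}{1-V^2}=\partial_\ell\Big(\frac{\dot V}{V'}\Big)$$
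solves (4) with right side zero. It vanishes on the horizon and is $O(R^{1/2})$.

The function $V^2/(1-V^2)=R/2m-1$ solves the same equation. The maximum principle gives $|\dot\varphi|\le a(R/2m-1)$ for every $a>0$. Hence $\dot\varphi=0$, and so $\dot V=0$.

*Step 3: $\kappa=0$.* The equation $\Delta V=V''+V'\operatorname{tr}\mathrm{II}=0$ now shows that $\operatorname{tr}\mathrm{II}$ has zero first variation. The Codazzi equation gives
$$\operatorname{div}\mathrm{II}-d\operatorname{tr}\mathrm{II}=\mathrm{Ric}_h(\partial_\ell,\cdot)|_{TS^2}=V^{-1}d_{S^2}V'=0$$
up to $O(s^2)$. So the first variation of $\mathrm{II}^\circ$ is trace-free and divergence-free on $S^2$. Such a tensor is the real part of a holomorphic quadratic differential, and therefore vanishes.

The first variation $\frac12\gamma^{-1}\partial_\ell\kappa$ of the shape operator is thus zero. Since $|\kappa|_\gamma\to0$ at infinity, $\kappa=0$.

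*Step 4.* We now have $u=\delta^*\xi$ with $\xi=\mathcal O(|z|^{1/2})$ and $P\xi=\beta u=0$. For large $|z|$, the Cartesian components of $\xi$ have Euclidean Laplacian $O(|z|^{-5/2})$. Each is therefore the sum of a Newton potential of size $O(|z|^{-1/2})$ and an exterior harmonic function of sublinear growth. So each has a limit at infinity. By (3) and (M), $\xi=\sum a_i\,df_i$. ∎

## 4. Approximate solutions and linear theory

Put $\varepsilon=1/p$ and take $x_0=0$. Constants below are independent of $\varepsilon$, and $\varepsilon$ is assumed small.

Let $m_y,b_y,H_i^y$ be the model data for $G=G(y)$. After a linear change of coordinates, $h(0)=\frac14m_0^2|dx|^2$. Put $A_y=\frac12m_yh(y)^{-1/2}$, so that $A_0=I$.

We move the background instead of the hole. Fix a small $r_0$ and a cutoff $\chi$ equal to $1$ for $|x|\le r_0$ and to $0$ for $|x|\ge2r_0$. For $y$ in a small closed ball $D$ about $0$, the formula
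$$\phi_y(x,\theta)=\big(x+\chi(x)(y+A_yx-x),\ \theta\big)$$
defines an equivariant diffeomorphism of $M$. The Einstein metric $g_y=\phi_y^*g$ agrees at $x=0$ with the constant metric
$$e_y=\tfrac14m_y^2|dx|^2+G(y).$$

We work on the manifold $M_p=M_p(\{|x|<\varepsilon\})$, which does not depend on $y$. The substitution $(x,\theta)=\varepsilon(z,\vartheta)$ identifies its part over $|x|<3r_0$ with a free $\mathbb Z^{k-1}$-quotient of part of $N$. The coefficients of $\varepsilon^2b_y$ in $(x,\theta)$ are those of (2), evaluated at $z=x/\varepsilon$.

Let $\eta(z)\in[0,1]$ be a cutoff equal to $0$ for $|z|\le2$ and to $1$ for $|z|\ge3$. Define
$$\tilde g_y=e_y+\eta(x/\varepsilon)(g_y-e_y)+\chi(x)(\varepsilon^2b_y-e_y),$$
and extend it by $g_y$. This is a smooth invariant metric on $M_p$.

Let $r=\min(|x|,r_0)$, extended by $r_0$. Near each point, use $N$, $\mathbb R^3\times\mathfrak t$ or $M$ as a local cover. On these covers $\tilde g_y$ has uniformly bounded geometry at scale $r$, and we take all local Hölder norms there. We write $v=\mathcal O(f)$ if $r^j|\nabla^j\partial_y^lv|\le C_{jl}f$ for all $j,l$. Then
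$$\tilde g_y-\varepsilon^2b_y=\mathcal O(r)\quad(|x|\le r_0),\qquad \tilde g_y-g_y=\mathcal O(\varepsilon/r)\quad(r\ge3\varepsilon). \tag{5}$$

We claim that
$$\mathcal R(\tilde g_y)=\mathcal O(\varepsilon r^{-2}). \tag{6}$$
Where $r\le3\varepsilon$ or $r=r_0$, this follows directly from (5). In between, write $\tilde g_y=e_y+a+a'$, with $a=g_y-e_y=\mathcal O(r)$ and $a'=\varepsilon^2b_y-e_y=\mathcal O(\varepsilon/r)$. Taylor's formula bounds the mixed difference:
$$\mathrm{Ric}(e_y+a+a')-\mathrm{Ric}(e_y+a)-\mathrm{Ric}(e_y+a')+\mathrm{Ric}(e_y)=\mathcal O(r^{-2}\cdot r\cdot\varepsilon/r).$$
The left side equals $\mathrm{Ric}(\tilde g_y)-\lambda g_y$, and (6) follows.

Fix $\alpha\in(0,1)$. Let $C^{j,\alpha}_a$ be the space of invariant sections with norm $\sum_{i\le j}\sup r^{a+i}|\nabla^iu|$ plus the correspondingly scaled Hölder seminorm, computed with $\tilde g_0$. For both 1-forms and 2-tensors, put
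$$\mathcal X=C^{2,\alpha}_{1/2},\qquad \mathcal Y=C^{0,\alpha}_{5/2}.$$

Let $Z_j=(1-\eta)H_j^0$, regarded also as a tensor on $M_p$. Then $\|Z_j\|_{\mathcal Y}\asymp\varepsilon^{1/2}$. Shrink $D$ so that the matrix $\int_N\langle Z_j,H_i^y\rangle\,d\mu$ is invertible for all $y\in D$, whether it is computed with $b_y$ or with $b_0$. Let $\mathcal X^\perp$ be the space of 2-tensors $u\in\mathcal X$ satisfying $\int_N\langle u,Z_j\rangle_{b_0}d\mu_{b_0}=0$ for $j=1,2,3$.

**Lemma 2.** *For $y\in D$, the maps $P_{\tilde g_y}:\mathcal X\to\mathcal Y$ and*
$$\mathbb L:\mathcal X^\perp\times\mathbb R^3\to\mathcal Y,\qquad \mathbb L(u,c)=L_{\tilde g_y}u-\sum c_jZ_j,$$
*are isomorphisms with uniformly bounded inverses. Here $\|(u,c)\|=\|u\|_{\mathcal X}+\varepsilon^{1/2}|c|$.*

*Proof.* The operators $L$ and $P$ are elliptic and formally self-adjoint, and they commute with a compact group. So both maps have index zero, and it suffices to prove a uniform lower bound.

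Suppose that $\|(u,c)\|=1$ and $\|\mathbb L(u,c)\|_{\mathcal Y}\to0$ along a sequence with $\varepsilon\to0$. We pass to subsequences freely, and assume that $y$ converges.

On $N$, the tensors $\varepsilon^{-3/2}u$ converge locally in $C^2$ to a tensor $u_\infty$. It satisfies
$$|u_\infty|\le C|z|^{-1/2},\qquad L_bu_\infty=\sum c_j^\infty Z_j,\qquad c^\infty=\lim\varepsilon^{1/2}c.$$
Pair the equation with $H_i$. By (3), the boundary terms on $|z|=\rho$ are $O(\rho^{-3/2})$, so $c^\infty=0$. Lemma 1 and the orthogonality conditions then give $u_\infty=0$.

It follows that $\|u\|_{\mathcal X}\to1$ and $\|Lu\|_{\mathcal Y}\to0$. By the Schauder estimates, there are points at which $r^{1/2}|u|$ is bounded away from zero. Since $u_\infty=0$, we have $r/\varepsilon\to\infty$ at these points. There are two cases.

If $r\to0$ at these points, rescale by $r$. By (5), the coefficients of $u$, multiplied by $r^{1/2}$, converge to harmonic functions on $\mathbb R^3\setminus\{0\}$. These are not all zero and are bounded by $C|x|^{-1/2}$. The singularity is removable, which contradicts Liouville's theorem.

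Otherwise $u$ converges to a nonzero invariant solution of $L_{g_y}u=0$ on $M\setminus(\{0\}\times T)$, with $|u|\le Cr^{-1/2}$. Cutting off a test tensor at distance $\rho$ from this orbit causes an error $O(\rho^3\rho^{-2}\rho^{-1/2})\to0$. So $u$ is a weak solution on $M$, hence smooth. This contradicts nondegeneracy.

The proof for $P$ is the same, with (M) in place of Lemma 1. ∎

## 5. Proof of Theorem B

### Solving modulo the obstruction

Consider the equation
$$\mathcal R(\tilde g_y+u)+\delta^*_{\tilde g_y+u}\,\beta_{\tilde g_y}u=\sum c_jZ_j,\qquad (u,c)\in\mathcal X^\perp\times\mathbb R^3. \tag{7}$$
It has the form $\mathcal R(\tilde g_y)+\mathbb L(u,c)+Q_y(u)=0$. By (6), the first term has $\mathcal Y$-norm $O(\varepsilon)$, and so do all its $y$-derivatives. Since $\|u\|_{C_0^{2,\alpha}}\le C\varepsilon^{-1/2}\|u\|_{\mathcal X}$, we have
$$\|Q_y(u)-Q_y(u')\|_{\mathcal Y}\le C\varepsilon^{-1/2}(\|u\|_{\mathcal X}+\|u'\|_{\mathcal X})\|u-u'\|_{\mathcal X}$$
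on balls of radius $O(\varepsilon)$. The contraction principle gives a solution $(u(y),c(y))$ of norm $O(\varepsilon)$.

Divide both the equation and the unknown by $\varepsilon$. The resulting map has uniformly bounded derivatives of every order on bounded sets, including derivatives in $y$. Its derivative in the unknown is uniformly invertible. By the implicit function theorem the solution is smooth in $y$, and
$$\|\partial_y^lu\|_{\mathcal X}\le C_l\,\varepsilon\qquad\text{for all }l\ge0. \tag{8}$$

Put $\hat g=\hat g_y=\tilde g_y+u(y)$. This metric is smooth because (7) is elliptic. It differs from $\tilde g_y$ by $O(\varepsilon^{1/2})$ in $C^{2,\alpha}_0$, so Lemma 2 also holds for $\hat g$. From now on, operators are taken with respect to $\hat g$ unless stated otherwise.

Applying $\beta$ to (7) gives $P(\beta_{\tilde g_y}u)=\sum c_j\beta Z_j$. Hence
$$\mathcal R(\hat g)=\sum c_jE_j,\qquad\text{where}\quad E_j=Z_j-\delta^*\omega_j,\quad \omega_j=P^{-1}\beta Z_j. \tag{9}$$
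By construction $\operatorname{div}\bar E_j=0$. Since $\|\beta Z_j\|_{\mathcal Y}\le C\varepsilon^{-1/2}$, we also have
$$\|\omega_j\|_{\mathcal X}\le C\varepsilon^{-1/2},\qquad |E_j|\le C\varepsilon^{-1/2}r^{-3/2}. \tag{10}$$

### The reduced action

Let $\mathcal S(g)=\int(\mathrm{scal}-(n-2)\lambda)\,d\mu$. Its first variation in the direction $v$ is $-\int\langle\overline{\mathcal R(g)},v\rangle\,d\mu$. Put $F(y)=\mathcal S(\hat g_y)$.

**Lemma 3.** *As $\varepsilon\to0$, we have $(\mathcal S(g)-F)/\varepsilon\to W$ in $C^2(D)$.*

*Proof.* Let $\rho=\varepsilon^{1/2}$. By (6) and (8), $|\mathcal R(\hat g)|\le C\varepsilon r^{-5/2}$. So the region $r\le\rho$ contributes $O(\varepsilon\rho^{1/2}+\rho^3)=O(\varepsilon^{5/4})$ to $F$. The corresponding region of $M$ contributes $O(\rho^3)$ to $\mathcal S(g_y)=\mathcal S(g)$.

On $r\ge\rho$, put $v=\hat g-g_y$. Then $|\nabla^jv|\le C\varepsilon r^{-1-j}$ for $j\le2$. Since $g_y$ is Einstein, the two action densities differ by
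$$\big[\operatorname{div}(\operatorname{div}v-d\operatorname{tr}v)+O(\varepsilon^2r^{-4})\big]\,d\mu,$$
computed with $g_y$. The error integrates to $O(\varepsilon^{3/2})$. The divergence gives a flux through $|x|=\rho$.

In the coordinates $x'=\frac12m_yx$, formula (2) gives
$$\varepsilon^2b_y-e_y=v_0+\mathcal O(\varepsilon^2r^{-2}),\qquad v_0=\psi\,(|dx'|^2-d\tau^2),\qquad\psi=\frac{2\varepsilon m_y}{|x'|}.$$
Replacing $v$ by $v_0$ and $g_y$ by $e_y$ changes the flux by
$$O(\varepsilon^2\rho^{-1}+\varepsilon\rho^{1/2}+\varepsilon\rho)=O(\varepsilon^{5/4}).$$
Now $\operatorname{div}v_0-d\operatorname{tr}v_0=-d\psi$. Its flux out of the exterior region is $-8\pi\varepsilon m_y\sqrt{\det G(y)}=-\varepsilon W(y)$. Therefore
$$\Theta:=F-\mathcal S(g)+\varepsilon W=O(\varepsilon^{5/4})\quad\text{in }C^0(D).$$

By (8), every $y$-derivative of $\hat g$ is bounded in $C_0^{2,\alpha}$. So every $y$-derivative of the action density is $O(r^{-2})\,d\mu$, which has bounded integral. Thus $\Theta$ is bounded in each $C^l(D)$. Interpolation gives
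$$\|\Theta\|_{C^2}\le C\|\Theta\|_{C^0}^{9/10}\|\Theta\|_{C^{20}}^{1/10}=O(\varepsilon^{9/8}).\qquad∎$$

**Lemma 4.** *For small $\varepsilon$ and all $y\in D$, we have $\partial_{y_i}F=\sum_jJ_{ij}c_j$, where $J(y)$ is smooth and invertible.*

*Proof.* Let $Y_i=(d\phi_y)^{-1}\partial_{y_i}\phi_y$. Then $\partial_{y_i}g_y=\mathcal L_{Y_i}g_y$, and $Y_i(0)$ is the $i$-th column of $A_y^{-1}$. Put
$$\Gamma_i=\mathcal L_{\eta(x/\varepsilon)Y_i}\,\hat g-\partial_{y_i}\hat g .$$
Since $\bar E_j$ is divergence-free, it is orthogonal to Lie derivatives of $\hat g$. So (9) gives the stated formula, with
$$J_{ij}=\int\langle\bar E_j,\Gamma_i\rangle\,d\mu.$$

For $r\ge3\varepsilon$ we have $\Gamma_i=(\mathcal L_{Y_i}-\partial_{y_i})(\hat g-g_y)$. For $r\le3\varepsilon$ we have $|\Gamma_i|\le C/\varepsilon$. Thus (5) and (8) give $|\Gamma_i|\le C\varepsilon r^{-2}$ everywhere. By (10), the region $r\ge\rho\varepsilon$ contributes at most $C\rho^{-1/2}$ to $J_{ij}$.

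Take any sequence with $\varepsilon\to0$ and $y$ convergent. Along a subsequence, locally on $N$,
$$\varepsilon^{-2}\hat g\to b,\qquad \varepsilon^{-1}\Gamma_i\to\sum_l(A_y^{-1})_{li}\,\mathcal L_{\eta\partial_{z_l}}b,\qquad E_j\to E_j^\infty=Z_j-\delta^*_b\omega_j^\infty.$$
Here $\bar E_j^\infty$ is divergence-free, $|\omega_j^\infty|\le C|z|^{-1/2}$, and $|E_j^\infty|\le C|z|^{-3/2}$.

The inner product, the measure and $\Gamma_i$ scale by $\varepsilon^{-4}$, $\varepsilon^3$ and $\varepsilon$ respectively. Together with the tail bound, this shows that $J_{ij}$ converges to the corresponding integral over $N$. We compute
$$\int_N\langle\bar E_j^\infty,\mathcal L_{\eta\partial_{z_l}}b\rangle\,d\mu=2\int_N\langle\bar E_j^\infty,H_l\rangle\,d\mu=2\int_N\langle Z_j,H_l\rangle\,d\mu .$$
The first equality replaces $\eta\partial_{z_l}$ by $\nabla f_l$. The second uses that $H_l$ is trace-free and divergence-free. In both integrations by parts, (3) shows that the boundary term on $|z|=\rho$ is $O(\rho^{-1/2})$.

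The last matrix is invertible. So $J$ is bounded and all its subsequential limits are invertible, which proves the lemma. ∎

### Existence and nondegeneracy

By Lemma 3, $F$ has a nondegenerate critical point $y_\varepsilon\to0$. By Lemma 4, $c(y_\varepsilon)=0$. By (9), $\hat g_{y_\varepsilon}$ is Einstein.

At $y_\varepsilon$ we have $\operatorname{Hess}F=J\,\partial_yc$, so $\partial_yc$ is invertible. Differentiating (9) there gives
$$(L-\delta^*\beta)\,\partial_{y_i}\hat g=\sum_j(\partial_{y_i}c_j)(Z_j-\delta^*\omega_j).$$
We already know that $P$ is invertible. By (1), each invariant 1-form $\xi$ of class $C^{1,\alpha}$ satisfies $\delta^*\xi=L(\delta^*P^{-1}\xi)$. It follows that each $Z_j$ lies in $L(\mathcal X)$.

By Lemma 2, $L(\mathcal X)$ and the $Z_j$ together span $\mathcal Y$. Hence $L$ is surjective. Having index zero, it is injective. Thus the new metric is nondegenerate.

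Finally, push $\hat g_{y_\varepsilon}$ forward by $\phi_{y_\varepsilon}$, and put $B_p=\phi_{y_\varepsilon}(\{|x|<\varepsilon\})$. Statement (a) is clear, and (b) follows from (5) and (8).

For (c), the ratio of $\hat g$ to $g_y$ tends to $1$ on $r\ge\varepsilon^{1/2}$. On $r\le\varepsilon^{1/2}$, the same holds for the ratio of $\hat g$ to $\varepsilon^2b_y$ and for that of $g_y$ to $e_y$. In (2) we have $1\le(1+|z|^{-1})^4\le16$, and the fibre metric is at most $G$. This proves Theorem B. ∎

## 6. Proof of Theorem A

### The starting point

Write the points of $S^7$ as $(\sqrt{t_j}\,e^{i\theta_j})_{j=1}^4$, and let $\iota$ be complex conjugation. Over the interior of $\Delta$ this is a standard chart, with
$$h_0=\sum\frac{dt_j^2}{4t_j},\qquad G_0=\sum t_j\,d\theta_j^2,\qquad \Lambda_0=2\pi\mathbb Z^4 .$$

The round metric $g_0$ is nondegenerate. On trace-free tensors, $L=\frac12\nabla^*\nabla+1$ is positive. On tensors $fg_0$, it acts by $\frac12(\nabla^*\nabla-12)$, and $12$ is not in the spectrum $0,7,16,\dots$ of $S^7$. If $\xi$ is invariant and $P\xi=0$, then $\xi$ is Killing by (1). It commutes with the maximal torus $T^4\subset SO(8)$, so it lies in $\mathfrak t$. Invariance under $\iota$ forces $\xi=0$.

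**Lemma 5.** *For each compact $Q\subset\Omega$ there is $\sigma>0$ with the following property. Suppose that $t\in Q$ and that the 2-jet of $G$ at $t$ is within $\sigma$ of that of $G_0$. Then for every neighbourhood $U$ of $t$ there is a nonempty open cone of vectors $w$ for which $W$ has a nondegenerate critical point in $U$.*

*Proof.* For $G_0$, with $a_j=w_j^2$, we have
$$\log W^2=\sum\log t_j+\log(a\cdot t).$$
This function has negative definite Hessian. Its differential along $\Delta$ is
$$\Big(\frac1{t_j}+\frac{a_j}{a\cdot t}\Big)_j\quad\text{modulo }\mathbf 1=(1,1,1,1).$$
Given $t\in\Omega$, take $a_j=5-1/t_j>0$. Then $a\cdot t=1$, and the differential vanishes.

The differential is moreover a submersive function of $a$ there, because the hyperplane $\{\dot a:\dot a\cdot t=0\}$ maps isomorphically onto $\mathbb R^4/\mathbb R\mathbf 1$. By the implicit function theorem, for every nearby 2-jet some $w$ makes the base point a nondegenerate critical point. Compactness of $Q$ gives a uniform $\sigma$. Finally, a nondegenerate critical point persists when $w$ is perturbed or rescaled. ∎

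### The iteration

Let $Q\subset\Omega$ be a compact neighbourhood of $K$, and take $\sigma\le1/10$ as in Lemma 5. Put $\sigma_i=2^{-i}\sigma$.

Since $K$ has empty interior, there are distinct points $q_i\in\operatorname{int}Q\setminus K$ whose accumulation set is exactly $K$. Choose disjoint closed balls $U_i\subset Q\setminus K$ centred at the $q_i$, with radii tending to zero.

Starting from $S^7$, we construct nondegenerate Einstein manifolds $(M_i,g_i)$ with $\mathrm{Ric}=6g_i$. The torus of $M_i$ is $T_i=\mathfrak t/\Lambda_i$, where $\Lambda_i=\Lambda_{i-1}+\mathbb Zv_i$. Its orbit space is $X_i=\Delta\setminus\bigcup_{j\le i}B_j$, and it has a standard chart over the interior $X_i^\circ$. We require the following.

1. $|v_i|\le2^{-i}$, and any four consecutive $v_j$ are linearly independent.
2. $\overline{B_i}\subset\operatorname{int}U_i$, and the ratios of the axes of $B_i$ are at most $2$, measured by $h_{i-1}$ at some point of $U_i$.
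3. $G_i-G_{i-1}$ has $C^2$-norm at most $\sigma_i$ on $Q\setminus\bigcup_{j\le i}\operatorname{int}U_j$.
4. Over $X_i^\circ\setminus U_i$, we have $e^{-\sigma_i}g_{i-1}\le g_i\le e^{\sigma_i}g_{i-1}$.
5. Over $X_i^\circ\cap U_i$, we have $e^{-\sigma_i}h_{i-1}\le h_i\le17h_{i-1}$ and $G_i\le e^{\sigma_i}G_{i-1}$.

Suppose that $M_{i-1}$ has been constructed. By condition 3, Lemma 5 applies to $G_{i-1}$ at $q_i$, with $U=\operatorname{int}U_i$. The isotropy algebras of $M_{i-1}$ are finitely many proper subspaces of $\mathfrak t$: the proper coordinate subspaces and the lines $\mathbb Rv_j$.

Rational directions are dense. So the cone in Lemma 5 contains a primitive $w\in\Lambda_{i-1}$ outside these subspaces and outside the span of the (at most) three preceding $v_j$. Its Killing field has no zeros. Apply Theorem B and put $v_i=w/p$. For large $p$, conditions 1–5 hold.

Each $M_i$ is simply connected. Indeed, the complement of $X_i^\circ\times T_i$ has codimension two, so $\pi_1(M_i)$ is a quotient of $\pi_1(X_i^\circ\times T_i)=\Lambda_i$. This lattice is generated by the standard basis of $\Lambda_0$ and by $v_1,\dots,v_i$. The Killing field of each generator has a zero, so its orbits are null-homotopic. Also, the section $\theta=0$ shows that $b_2(M_i)\ge b_2(X_i)=i$.

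### The limit

Since the $U_j$ are disjoint, conditions 4 and 5 give
$$\tfrac12h_0\le h_i\le20h_0\ \text{ and }\ G_i\le2G_0\quad\text{on }X_i^\circ,\qquad G_i\ge\tfrac12G_0\quad\text{off }\bigcup_jU_j. \tag{11}$$
By (11) and condition 1, the orbits of $T_i$ have diameter $O(2^{-i})$. So $M_i$ is Gromov–Hausdorff close to $(X_i,d_i)$, where the quotient distance $d_i$ is the completed length metric of $h_i$.

Clearly $d_i\ge d_0/\sqrt2$. For the reverse inequality, follow an $h_0$-minimizing segment between two points of $X_i^\circ$. Whenever it meets some $\overline{B_j}$ with $j\le i$, replace the part up to its last point in $\overline{B_j}$ by a shortest path on $\partial B_j$, and continue. The ellipsoids have disjoint closures and uniformly bounded axis ratios, and $h_0$ is uniformly comparable to the Euclidean metric on $\Omega$. So the length increases by at most a universal factor. Hence $d_i\le Cd_0$.

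Let $X=\bigcap X_i$. It is $o(1)$-dense in $X_i$, because $\operatorname{diam}B_j\to0$. By Arzelà–Ascoli, a subsequence of the $d_i$ converges uniformly on $X\times X$ to a distance $d$ comparable to $d_0$. Along it, $M_i\to(X,d)$. This proves statement 1.

The normalized volume of $S^7$ pushes forward to $\nu_0$. That of $M_i$ pushes forward to the normalization of
$$\sqrt{\det g_i/\det g_0}\;\nu_0|_{X_i}.$$
By (11), this density is uniformly bounded above. It is uniformly bounded below off $\bigcup U_j$, and in particular on $K$ and on $\Delta\setminus\Omega$. Passing to a weak limit $\nu$ proves statement 2.

Every neighbourhood in $X$ of a point of $K$ contains infinitely many of the spheres $\partial B_j$. These spheres are linearly independent in $H_2(X)$. Indeed, radial projection from the centre of $B_l$ is a continuous map $X\to S^2$, and its degree on $\partial B_j$ is $\delta_{jl}$. This proves statement 3. ∎

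### Proof of the Corollary

For $n=7$, take $K$ of positive measure. For $n\ge9$, multiply by a round $S^{n-7}$ with Einstein constant $6$.

For $n=8$, start instead from the Einstein product $S^3\times S^5\subset\mathbb C^2\times\mathbb C^3$, with the action of $T^5$ and complex conjugation. The orbit space is the product of an interval and a triangle.

This metric is nondegenerate. The operator $L$ is positive on the trace-free tensors of each factor. On mixed tensors it equals $\frac12\nabla^*\nabla$, and there are no parallel ones. On function multiples of either factor metric it is $\frac12(\nabla^*\nabla-2\lambda)$, while the spectrum on functions is $\lambda\cdot\{0,\frac54,\frac32,\frac{11}4,\dots\}$. The argument for $P$ is unchanged, since $T^5$ is a maximal torus.

Again $\log W^2=\sum\log t_j+\log(a\cdot t)$ up to a constant, with $a_j$ proportional to $w_j^2$. For $a=(1,\dots,1)$ the barycentre is a nondegenerate critical point, and the differential there is submersive in $a$. So Lemma 5 holds with $\Omega$ a small neighbourhood of the barycentre. The rest of this section applies with five consecutive $v_j$ in place of four. ∎
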